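\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\ZZ{\mathbb{Z}}
\def\KK{\mathbb{K}}
\def\OO{\mathcal{O}}
\def\DD{\mathcal{D}}
\def\AA{\mathcal{A}}
\def\EE{\mathcal{E}}
\def\CC{\mathcal{C}}
\def\TT{\mathcal{T}}
\def\PP{\mathsf{P}}
\def\RR{\mathsf{R}}
\def\MH{\mathrm{MH}}
\def\Tor{\mathrm{Tor}}
\def\Coinv{\mathrm{Coinv}}
\def\Fun{\mathrm{Fun}}
\def\Sp{\mathrm{Sp}^{\mathrm{fin}}}
\def\ev{\mathrm{ev}}
\def\tp{\mathrm{top}}
\def\rad{\operatorname{rad}}
\def\gd{\operatorname{gl.dim}}

\title{Finiteness of the global dimension of a tiled order is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over any discrete valuation ring, no algorithm decides whether a tiled order has finite global dimension. As a corollary, the finite global dimensions of tiled orders of size $n$ are not bounded by any computable function of $n$. This settles in the negative the problem, going back to Tarsy, of finding an effective bound for them. We also construct a tiled order of infinite finitistic dimension. The reduction of a tiled order modulo the uniformizer is a distance algebra, so its homological dimensions are detected by magnitude homology with coefficients in distance modules. We show that the projective resolutions computing this homology can simulate any Turing machine.
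\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\OO$ be a discrete valuation ring with uniformizer $\pi$ and residue field $\KK$. A tiled order of size $n$ is a ring of the form
\[
\Lambda=(\pi^{\lambda_{ij}}\OO)\subseteq M_n(\OO),\qquad \lambda_{ii}=0,\quad \lambda_{ij}+\lambda_{jl}\geq\lambda_{il}.
\]
In \cite{Tarsy} Tarsy conjectured that a finite global dimension of such an order is at most $n-1$. Jategaonkar \cite{Jat} proved that, up to conjugation, only finitely many tiled orders of size $n$ have finite global dimension. So there is a largest finite value $g(n)$. Kirkman and Kuzmanovich \cite{KK} confirmed the conjecture when all exponents $\lambda_{ij}$ are $0$ or $1$. Fujita \cite{Fuj} disproved it in general, and further counterexamples were found by Rump \cite{Rump} and by Jansen and Odenthal \cite{JO}. The problem of bounding $g(n)$ remained open. The best lower bound known to us is the linear one from \cite{JO}: $g(n)\geq 2n-8$ for even $n\geq 8$.

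The goal of this paper is to show that there is no effective bound at all. We prove that the property $\gd\Lambda<\infty$ is undecidable, already for exponents $\lambda_{ij}\in\{0,1,2\}$, and that
\[
g(n)\ \text{is not bounded above by any computable function of } n
\]
(Theorem \ref{th:main}). In particular, no linear, polynomial or exponential version of Tarsy's conjecture holds. The same construction gives a tiled order whose lattices have unbounded finite projective dimensions (Theorem \ref{th:findim}). This answers the finitistic dimension question for tiled orders, studied in \cite{GH}. As a by-product, finiteness of the global dimension is undecidable for finite-dimensional algebras (Corollary \ref{cor:algebras}). Hence Schofield's bound for a finite global dimension in terms of the dimension \cite{Sch}, discussed in \cite{HZ}, cannot be made computable.

Our starting point is the theorem of Asao and Ivanov \cite{AI} that the magnitude homology of a finite quasimetric space $X$ with coefficients in a distance module is a derived functor, namely Tor over the distance algebra $\sigma X$. It was used to compute magnitude homology in \cite{AW,IM}, and it led to the study of distance algebras in \cite{CX}. We apply it to orders. The exponents of the orders that we consider define a quasimetric space $X$ with $\Lambda/\pi\Lambda\cong\sigma X$, and for $m\geq1$ we obtain
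\[
\gd\Lambda\leq m\quad\Longleftrightarrow\quad \MH_m(X,\rad\Lambda/\pi\rad\Lambda)=0 .
\]
The right-hand side involves only the residue field. Being a derived functor, it can be computed from any projective resolution. We use resolutions over a periodic poset, in which taking syzygies iterates a prescribed functor on the derived category of a finite poset. The global dimension is finite if and only if this functor is nilpotent.

It remains to show that such functors can compute. We construct a finite poset $Q$ whose modules can store a module over $Q\sqcup Q$ in such a way that a derived tensor functor retrieves it, up to a multiplicity. This is possible because the incidence relations of a poset with $2^\kappa$ elements and no chains of four elements can be enforced by $O(\kappa^2)$ relations between operators. Iterating, we obtain a stack, and two stacks simulate a Turing machine. The result then follows from Hooper's theorem on the immortality problem \cite{Hoo}.

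Several ingredients are borrowed. The periodic poset of a tiled order is used in \cite{Rump}, and the algebras $\Lambda/\pi\Lambda$ are studied in \cite{Fuj2}. The relation between homological dimension and nilpotence of a bimodule is known for trivial extensions \cite{MY}. Finitely presented algebras are realized as localizations of directed algebras in \cite{NRS}. In Subsection \ref{ss:decoding} we pass to a Verdier quotient, split an idempotent at the cost of adding an odd shift, and lift a two-dimensional diagram back. We recall this device from the preprint \cite{OAI}, to which the failure of the little finitistic dimension conjecture for general algebras should be credited. We quote that preprint from memory and use none of its statements. To our knowledge the stack, its realization by tiled orders and the undecidability results are new.

\section{Background on distance modules and kernels}

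All modules are right modules. Morphisms and functors are composed from left to right.

\subsection{Distance modules}

Let $X$ be a finite quasimetric space with finite integral distances. The distance algebra $\sigma X$ has a $\KK$-basis of pairs $(x,y)$, graded by $d(x,y)$. The product $(x,y)(y,z)$ equals $(x,z)$ if $d(x,y)+d(y,z)=d(x,z)$, and all other products of basis elements vanish. Let $S$ be the quotient of $\sigma X$ by the ideal of elements of positive degree.

A distance module is the same as a graded $\sigma X$-module $M=\bigoplus_xM(x)$, and $\Coinv(M)=M\otimes_{\sigma X}S$. The magnitude homology $\MH_m(X,M)$ is the homology of an explicit complex whose $m$-th term is the sum of the spaces $M(x_0)$ over all tuples $(x_0,\dots,x_m)$ with $x_i\neq x_{i+1}$. We always take the direct sum over the length grading.

\begin{theorem}[{\cite[Th.~4.7, Th.~5.3]{AI}}]\label{th:AI}
For any distance module $M$ there are isomorphisms
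$\MH_m(X,M)\cong(L_m\Coinv)(M)\cong\Tor^{\sigma X}_m(M,S)$.
\end{theorem}

\subsection{Kernels}

A module over a poset is a covariant functor to $\KK$-vector spaces. For a convex subset $E$ we denote by $\KK_E$ the module equal to $\KK$ on $E$, with identity maps, and to zero elsewhere. For a finite poset $Q$ all modules are assumed finite-dimensional, and $\DD(Q)$ is their bounded derived category.

A \emph{kernel} from $Q$ to $Q'$ is an object $K$ of $\DD(Q^{op}\times Q')$. It defines a functor
\[
\DD(Q)\longrightarrow\DD(Q'),\qquad V\mapsto VK=V\otimes^L_QK .
\]
Kernels are composed by the derived tensor product. Evaluating on representable modules, we see that $K=0$ if and only if $VK=0$ for all modules $V$. For the external product over $\KK$ we have
\begin{equation}\label{eq:box}
(K\boxtimes L)(K'\boxtimes L')\cong KK'\boxtimes LL',\qquad K\boxtimes L=0\iff K=0\text{ or }L=0 .
\end{equation}

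\subsection{Circuits}

Call a subset $U\subseteq Q\times Q'$ \emph{monotone} if $a'\leq a$, $(a,b)\in U$ and $b\leq b'$ imply $(a',b')\in U$. An \emph{elementary kernel} is a kernel $\KK_E$, where $E=U\setminus(Q\times Z)$ for a monotone subset $U$ and an upper set $Z\subseteq Q'$. We will use three examples.
\begin{enumerate}
\item For a monotone map $f:Q'\to Q$, the set $U=\{a\leq f(b)\}$ with $Z=\varnothing$ gives the pullback $f^*$.
\item For a monotone map $f:Q\to Q'$, the set $U=\{f(a)\leq b\}$ with $Z=\varnothing$ gives the derived left Kan extension $f_!$.
\item For $Q'=Q$, the set $U=\{a\leq b\}$ gives the functor replacing the values on $Z$ by zero.
\end{enumerate}
A \emph{circuit} of length $r$ from $Q_0$ to $Q_r$ is a sequence of finite posets $Q_0,\dots,Q_r$ together with pairs $(U_j,Z_j)$ defining elementary kernels $K_j$ from $Q_j$ to $Q_{j+1}$. It \emph{computes} the kernel $K_0\cdots K_{r-1}$. A circuit can be lengthened by inserting identities.

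\begin{lemma}\label{lem:closure}
From circuits for given kernels one can effectively construct circuits for their composites, external products and finite direct sums.
\end{lemma}
\begin{proof}
For composites we concatenate. In the other two cases we first make the lengths equal. The external product of elementary kernels given by $(U,Z)$ and $(U',Z')$ is given by $U\times U'$ and the set of pairs having a coordinate in $Z$ or in $Z'$. For a direct sum we pull back along the fold map $Q_0\sqcup\dots\sqcup Q_0\to Q_0$, run the circuits side by side, and push forward along the fold map of $Q_r$.
\end{proof}

Let $\Sp$ be the stable $\infty$-category of finite spectra \cite{Lur}. Taking chains with coefficients in $\KK$ gives an exact functor $N\mapsto\KK\wedge N$ from $\Fun(Y,\Sp)$ to $\DD(Y)$. We call a kernel \emph{topological} if it has the form $\KK\wedge N$ with $N\in\Fun(Q^{op}\times Q',\Sp)$. The following statement is proved in the Appendix.

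\begin{proposition}\label{prop:realization}
Some shift of any topological kernel is computed by a circuit.
\end{proposition}

\section{Magnitude homology of a tiled order}

\subsection{Periodic posets}

A \emph{periodic poset} $\Pi$ of period $n$ is a partial order $\preccurlyeq$ on $\ZZ$ such that:
\begin{enumerate}
\item $a\prec b$ implies $a<b$;
\item $a\preccurlyeq b$ if and only if $a+n\preccurlyeq b+n$;
\item $a\prec a+n$, and for all $a,b$ there is $s$ with $a\preccurlyeq b+sn$.
\end{enumerate}
For $i,j\in X=\{1,\dots,n\}$ we set
\[
\lambda_{ij}=\min\{s\mid i\preccurlyeq j+sn\},\qquad d(i,j)=j-i+n\lambda_{ij}.
\]
The numbers $\lambda_{ij}$ are the exponents of a tiled order $\Lambda$, and $d$ is a quasimetric on $X$. For $a\equiv i$ and $b\equiv j$ modulo $n$, we have $a\preccurlyeq b$ if and only if $b-a\geq d(i,j)$.

The elements $\pi^{\lambda_{ij}}E_{ij}$ form an $\OO$-basis of $\Lambda$. The product of $\pi^{\lambda_{ij}}E_{ij}$ and $\pi^{\lambda_{jl}}E_{jl}$ is nonzero modulo $\pi\Lambda$ exactly when $\lambda_{ij}+\lambda_{jl}=\lambda_{il}$, that is, when $d(i,j)+d(j,l)=d(i,l)$. Therefore
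\begin{equation}\label{eq:reduction}
\Lambda/\pi\Lambda\cong\sigma X,\qquad \Lambda/\rad\Lambda\cong S .
\end{equation}

The representable $\Pi$-modules $\KK_{\succcurlyeq a}$ are projective. For a $\Pi$-module $V$ and $b\in\Pi$ we set
\[
\tp_b(V)=V(b)\Big/\sum_{a\prec b}\mathrm{Im}\big(V(a)\to V(b)\big).
\]
We denote the left derived functors of $\tp_b$ by $\Tor_m(V,b)$, also when $V$ is a bounded complex. Restriction to the set $\{a\preccurlyeq b\}$ is exact and preserves projectives. Hence $\Tor_*(V,b)=0$ if $V$ is acyclic at all $a\preccurlyeq b$.

\subsection{Lattices and distance modules}

For a $\Pi$-module $V$, let $t$ be the endomorphism of $\bigoplus_bV(b)$ given by the maps $V(b-n)\to V(b)$, and let $\overline V$ be its cokernel. For $b\equiv i$, let $(i,j)$ act by the map $V(b)\to V(b+d(i,j))$. If $d(i,j)+d(j,l)>d(i,l)$, then the composite of the actions of $(i,j)$ and $(j,l)$ factors through $t$. So $\overline V$ is a distance module over $X$.

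We also need functors from $\Pi$ to $\OO$-modules. A \emph{lattice diagram} is a subfunctor $V_\OO$ of a finite sum $F_\OO$ of representable functors $\OO_{\succcurlyeq a}$ such that all values of $F_\OO/V_\OO$ are free. Then $V=V_\OO/\pi V_\OO$ is a submodule of a finite sum of representable $\Pi$-modules, so $t$ is injective on it.

The sum $\mathbf V=\bigoplus_bV_\OO(b)$ is a module over the ring $(t^{\lambda_{ij}}\OO[t])$. Here $t^sE_{ij}$ acts on $V_\OO(b)$, for $b\equiv i$, by the map to $V_\OO(b+j-i+sn)$. Thus
\[
V_\Lambda=\mathbf V/(t-\pi)\mathbf V
\]
is a $\Lambda$-module. It is finitely generated over $\OO$, since $\mathbf V$ is finitely generated over $\OO[t]$.

\begin{proposition}\label{prop:three}
For any lattice diagram, the module $V_\Lambda$ is free over $\OO$ and
\[
\Tor^\Lambda_m(V_\Lambda,S)\cong\MH_m(X,\overline V)\cong\bigoplus_{b\in\Pi}\Tor_m(V,b).
\]
\end{proposition}
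\begin{proof}
Assume that $\pi v=(t-\pi)w$ in $\mathbf V$. Since $t$ is injective on $\mathbf V/\pi\mathbf V$, we have $w=\pi w'$, and then $v=(t-\pi)w'$. So $V_\Lambda$ is torsion-free, hence free. Clearly $V_\Lambda/\pi V_\Lambda\cong\overline V$. A projective resolution of $V_\Lambda$ reduces modulo $\pi$ to a projective resolution of $\overline V$ over $\sigma X$. So the first isomorphism follows from \eqref{eq:reduction} and Theorem \ref{th:AI}.

Let $F_\bullet\to V$ be a resolution by sums of representable $\Pi$-modules. Since $t$ is injective on $V$ and on each $F_m$, the complex $\overline F_\bullet$ is a resolution of $\overline V$. For $a\equiv i$ the distance module $\overline{\KK_{\succcurlyeq a}}$ is a shift of $(i,i)\cdot\sigma X$, so this resolution is projective. If $a\prec b$, $a\equiv i$ and $b\equiv j$, then $a\preccurlyeq b-d(i,j)$ for $i\neq j$, and $a\preccurlyeq b-n$ for $i=j$. It follows that $\Coinv(\overline W)\cong\bigoplus_b\tp_b(W)$ naturally in a $\Pi$-module $W$. The second isomorphism now follows from Theorem \ref{th:AI}.
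\end{proof}

The ring $\Lambda$ is semiperfect and module-finite over $\OO$. So a finitely generated module $L$ has projective dimension less than $m$ if and only if $\Tor_m^\Lambda(L,S)=0$, and $\gd\Lambda$ is the projective dimension of $S$.

\begin{corollary}\label{cor:gldim}
Set $M=\bigoplus_{i=1}^n\overline{\KK_{\succ i}}$. For $m\geq1$ the following are equivalent:
\begin{enumerate}
\item $\gd\Lambda\leq m$;
\item $\MH_m(X,M)=0$;
\item $\Tor_m(\KK_{\succ a},b)=0$ for all $a,b\in\Pi$.
\end{enumerate}
For fixed $\KK$, these conditions are decidable from $m$ and the matrix $(\lambda_{ij})$.
\end{corollary}
\begin{proof}
The quotient $\OO_{\succcurlyeq i}/\OO_{\succ i}$ is a copy of $\OO$ on which $t$ acts by zero. Therefore the lattice diagram $V_\OO=\OO_{\succ i}$ gives an exact sequence $0\to V_\Lambda\to E_{ii}\Lambda\to\KK\to0$, and $V_\Lambda=E_{ii}\rad\Lambda$. So the equivalence follows from Proposition \ref{prop:three} and periodicity. The magnitude complex of $M$ is finite-dimensional in each degree and is given by explicit integer matrices. Hence (2) is a rank computation over the prime field.
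\end{proof}

\section{The tiled order of a circuit}

\subsection{Layers}

Fix a circuit of length $r\geq2$ from $Q$ to $Q$ computing a kernel $K$. Extend the data $Q_j,U_j,Z_j,K_j$ periodically to all $j\in\ZZ$. Let $Q_j^+=Q_j\cup\{\top_j\}$, where $\top_j$ is a new greatest element. We order the disjoint union $\Pi$ of the \emph{layers} $Q_j^+$ as follows.
\begin{enumerate}
\item Each layer keeps its order.
\item For $a\in Q_j^+$ and $b\in Q_{j+1}^+$, we have $a\prec b$ if and only if $(a,b)\in U_j$ or $b\in Z_j\cup\{\top_{j+1}\}$.
\item For $l\geq j+2$, every element of $Q_j^+$ is less than every element of $Q_l^+$.
\end{enumerate}
This relation is transitive because $U_j$ is monotone and $Z_j$ is an upper set.

Number the elements by integers, layer after layer, using linear extensions of the layers that repeat with period $r$. Let the layers $0,\dots,r-1$ receive the numbers $1,\dots,n$. Then $\Pi$ is a periodic poset of period $n$, and (3) implies $\lambda_{ij}\leq2$. We call the associated order $\Lambda$ the \emph{tiled order of the circuit}.

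\subsection{Syzygies}

Let $V$ be a bounded complex of $\Pi$-modules with finite-dimensional values, acyclic on all layers below the $j$-th. Choose a finite resolution $F$ of $V|_{Q_j^+}$ by sums of representable $Q_j^+$-modules. Let $\widetilde F$ be the complex of the corresponding representable $\Pi$-modules. Define $V'$ by the triangle
\begin{equation}\label{eq:triangle}
V'\longrightarrow\widetilde F\longrightarrow V\longrightarrow V'[1].
\end{equation}
Then $V'$ is acyclic on all layers up to the $j$-th. For $b$ in a layer above the $j$-th we have $\tp_b\widetilde F=0$, and hence
\begin{equation}\label{eq:shift}
\Tor_m(V,b)\cong\Tor_{m-1}(V',b).
\end{equation}
We say that $V$ is \emph{concentrated} on $Q_j$ if it is acyclic at all other points of $\Pi$, including $\top_j$.

\begin{lemma}\label{lem:step}
\leavevmode
\begin{enumerate}
\item If $V$ is concentrated on $Q_j$, then $V'$ is concentrated on $Q_{j+1}$, and $V'|_{Q_{j+1}}\cong(V|_{Q_j})K_j$.
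\item If $V=\KK_{\succ a}$ and $j$ is the first layer on which $V$ is nonzero, then $V'$ is concentrated on $Q_{j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $b\succ\top_j$ are those of $Z_j\cup\{\top_{j+1}\}$ and those of the layers $l\geq j+2$. For such $b$ we have $\widetilde F(b)=F(\top_j)\simeq V(\top_j)$. In both cases the map $V(\top_j)\to V(b)$ is a quasi-isomorphism. Hence $V'$ is acyclic at $b$, and so it is concentrated on $Q_{j+1}$.

In case (1) we have $V'\simeq\widetilde F$ on $Q_{j+1}$. This complex is acyclic on $Z_j$, so it is quasi-isomorphic to the quotient obtained by replacing its values on $Z_j$ by zero. In this quotient the summand represented by $\top_j$ disappears, and the summand represented by $a\in Q_j$ becomes $K_j(a,-)$. Thus the quotient is $F|_{Q_j}\otimes_{Q_j}K_j$. It remains to note that $F|_{Q_j}$ is a projective resolution of $V|_{Q_j}$.
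\end{proof}

\begin{theorem}\label{th:circuit}
Let $V$ be a $Q$-module, placed on $Q_0$ and extended to $\Pi$ by zero.
\begin{enumerate}
\item If $VK^N=0$ for some $N$, then $\Tor_m(V,b)=0$ for all $b$ and all large $m$.
\item If $VK^N\neq0$, then $\Tor_m(V,b)\neq0$ for some $b$ and some $m\geq rN$.
\end{enumerate}
Moreover, $\gd\Lambda<\infty$ if and only if the kernel $K$ is nilpotent.
\end{theorem}
\begin{proof}
Apply the construction $V\mapsto V'$ repeatedly, $rN$ times. By Lemma \ref{lem:step} the result $W$ is concentrated on $Q_{rN}$, where it equals $VK^N$. If $W\simeq0$, then the triangles \eqref{eq:triangle} build $V$ from finitely many bounded complexes of projectives. This proves (1).

Otherwise, let $H_e(W)$ be the lowest nonzero homology module. We have $e\geq0$, since the kernels $K_j$ are ordinary bimodules. Let $b$ be a minimal point of the support of $H_e(W)$. Then $\Tor_e(W,b)=\tp_bH_e(W)\neq0$, and \eqref{eq:shift} gives $\Tor_{e+rN}(V,b)\neq0$. This proves (2).

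Assume that $K$ is nilpotent. Then every sufficiently long composite $K_jK_{j+1}\cdots K_l$ vanishes. By Lemma \ref{lem:step}, the construction applied to $\KK_{\succ a}$ reaches zero after finitely many steps. So $\Tor_m(\KK_{\succ a},b)=0$ for all $b$ and all large $m$. Up to periodicity there are finitely many $a$, and Corollary \ref{cor:gldim} gives $\gd\Lambda<\infty$.

Conversely, assume that $K^N\neq0$ with $N\geq1$. Choose a module $V$ with $VK^N\neq0$. By (2), some composition factor $\KK_{\{a\}}$ of $V$ has $\Tor_m(\KK_{\{a\}},b)\neq0$ for some $m\geq rN\geq2$. Then $\Tor_{m-1}(\KK_{\succ a},b)\neq0$, and Corollary \ref{cor:gldim} gives $\gd\Lambda\geq rN$.
\end{proof}

\section{A stack of poset modules}

The aim of this section is to prove the following theorem.

\begin{theorem}\label{th:stack}
There are a finite poset $Q$ and topological kernels $\PP_0,\PP_1,\RR_0,\RR_1$ from $Q$ to $Q$ such that for every $Q$-module $V$:
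\begin{enumerate}
\item $V\PP_a$ is a module, that is, it has homology only in degree $0$;
\item $V\PP_a\RR_b=0$ for $a\neq b$;
\item $V\PP_a\RR_a$ has homology isomorphic to $V$ in degrees $0$ and $1$, and no other homology.
\end{enumerate}
\end{theorem}

\subsection{Systems of operators}

Fix a positive integer $\kappa$. A \emph{system} in a category is an object with endomorphisms $r_i$ and $e_{is}$, for $i\in\{0,1,2\}$ and $1\leq s\leq\kappa$, satisfying
\begin{equation}\label{eq:system}
\begin{gathered}
e_{is}e_{is}=e_{is},\qquad e_{is}e_{js'}=e_{js'}e_{is},\qquad r_ir_j=r_jr_i,\\
r_ie_{is}=r_i,\qquad r_ie_{js}=e_{js}r_i\quad(i\neq j).
\end{gathered}
\end{equation}
Let $\Gamma$ be the set consisting of these symbols, a symbol $1$ for the identity, and one extra symbol for the product of each pair required to commute. Then \eqref{eq:system} can be written as a list $\Theta$ of relations of the form $fg=h$ with $f,g,h\in\Gamma$. We add to $\Theta$ the relations $1f=f$ and $f1=f$. Both $\Gamma$ and $\Theta$ have $O(\kappa^2)$ elements.

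Define a poset $Q$ with elements of three ranks.
\begin{itemize}
\item The elements of rank $0$ are $v_0,v_1,v_2$.
\item The elements of rank $1$ are $f_{ij}$, for $f\in\Gamma$ and $0\leq i<j\leq2$. The element $f_{ij}$ lies above $v_i$ and $v_j$.
\item The elements of rank $2$ are the relations $\theta=(fg=h)$ of $\Theta$. The element $\theta$ lies above $f_{01}$, $g_{12}$, $h_{02}$ and all $v_i$.
\end{itemize}
Since $|Q|=O(\kappa^2)$, we can fix $\kappa$ so large that
\begin{equation}\label{eq:small}
2|Q|<2^\kappa .
\end{equation}

A system $Y$ defines a functor $\widehat Y$ on $Q$ which takes the value $Y$ at every point. It sends $v_i<f_{ij}$ to $f$, and $f_{01}<\theta$ to $g$. It sends $v_j<f_{ij}$, $g_{12}<\theta$ and $h_{02}<\theta$ to the identity. It is well defined because $fg=h$. Let $\Sigma$ be the set of arrows of the last three types together with the arrows $v_i<1_{ij}$.

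\begin{lemma}\label{lem:system}
A functor $F$ from $Q$ to any category which inverts $\Sigma$ defines a system on the object $F(v_0)$. This construction is compatible with functors out of that category and with isomorphisms of $F$. It sends $\widehat Y$ to $Y$.
\end{lemma}
\begin{proof}
Set $[f]_{ij}=F(v_i<f_{ij})F(v_j<f_{ij})^{-1}$. For $\theta=(fg=h)$, both $[f]_{01}[g]_{12}$ and $[h]_{02}$ give $F(v_0<\theta)$ when composed with the isomorphism $F(v_2<\theta)$. Hence $[f]_{01}[g]_{12}=[h]_{02}$.

The morphisms $u=[1]_{01}$ and $u'=[1]_{12}$ are invertible. Put $f^\flat=[f]_{01}u^{-1}$. The relations $f1=f$ and $1f=f$ give $[f]_{02}=f^\flat uu'$ and $[f]_{12}=u^{-1}f^\flat uu'$. So $f^\flat g^\flat=h^\flat$ for every relation of $\Theta$, and $1^\flat$ is the identity. The remaining claims are clear from these formulas.
\end{proof}

\subsection{Encoding}

Set $B=Q\sqcup Q$. By \eqref{eq:small} we can label the elements of $B$ by distinct strings from $\{0,1\}^\kappa$, none of which is $11\cdots1$. By a \emph{chain} we mean a non-empty totally ordered subset $x\subseteq B$. A chain has at most one element of each rank. Let $\ell_i(x)$ be the label of its element of rank $i$, or $11\cdots1$ if there is no such element. The three strings $\ell_i(x)$ determine $x$.

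For a $B$-module $V$ we define a system of vector spaces on
\[
Y(V)=\bigoplus_xV(\min x).
\]
The operator $e_{is}$ is the projection onto the summands for which the $s$-th bit of $\ell_i(x)$ is $1$. To define $r_i$, let $x'$ be obtained from $x$ by deleting its element of rank $i$, if there is one. Then $r_i$ sends the summand $x$ to the summand $x'$ by the map $V(\min x)\to V(\min x')$, and to zero if $x'$ is empty. The relations \eqref{eq:system} are immediate.

For $c\in B$, the same rules define a system of pointed sets on
\[
Y_c=\{x\mid c\leq\min x\}\cup\{*\},
\]
with $*$ in the role of zero. It depends contravariantly on $c$. So $(c,q)\mapsto\widehat{Y_c}(q)$ is a functor from $B^{op}\times Q$ to finite pointed sets. Its linearization is a topological kernel $\PP$ from $B$ to $Q$. For each $q$ the module $\PP(-,q)$ is a sum of representables, one for each chain. Therefore
\begin{equation}\label{eq:encoding}
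V\PP\cong\widehat{Y(V)} .
\end{equation}

\subsection{Decoding}\label{ss:decoding}

We use the following theorem of Balmer and Schlichting \cite[Th.~1.5]{BS}. The idempotent completion $\TT^\natural$ of a triangulated category $\TT$ is triangulated, and the embedding $\TT\to\TT^\natural$ is fully faithful and exact. Any exact functor from $\TT$ to an idempotent complete triangulated category extends to an exact functor on $\TT^\natural$.

If $Z\in\TT^\natural$ is the image of an idempotent $\varepsilon$ of an object of $\TT$, then the cone of $1-\varepsilon$ is $Z\oplus Z[1]$. Hence
\begin{equation}\label{eq:double}
Z\oplus Z[1]\ \text{ is isomorphic to an object of }\TT .
\end{equation}

\begin{proposition}\label{prop:decoding}
There is a topological kernel $\RR$ from $Q$ to $B$ such that, for every $B$-module $V$, the complex $V\PP\RR$ has homology isomorphic to $V$ in degrees $0$ and $1$, and no other homology.
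\end{proposition}
\begin{proof}
Let $\CC=\Fun(Q^{op},\Sp)$, and let $h\CC$ be its triangulated homotopy category. Let $y:Q\to\CC$ be the stable Yoneda functor, so that $y(q)$ is the sphere spectrum on $\{q'\leq q\}$ and zero elsewhere. Each $B$-module $V$ defines an exact functor
\[
\ev_V:h\CC\longrightarrow\DD(\mathrm{pt}),\qquad N\mapsto V\PP\otimes^L_Q(\KK\wedge N),
\]
whose composite with $y$ is $V\PP$. Let $\TT$ be the Verdier quotient of $h\CC$ by the thick subcategory of objects killed by all $\ev_V$. The functors $\ev_V$ descend to $\TT$ and extend to $\TT^\natural$. By \eqref{eq:double}, an object of $\TT^\natural$ killed by all of them is zero. So a morphism of $\TT^\natural$ inverted by all of them is invertible.

\emph{Step 1: a diagram in $\TT^\natural$.}
By \eqref{eq:encoding}, the functor $y:Q\to\TT$ inverts $\Sigma$. Lemma \ref{lem:system} gives a system on $y(v_0)$ which $\ev_V$ sends to $Y(V)$.

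For a chain $x$, let $\varepsilon_x$ be the product over all $i,s$ of $e_{is}$ or $1-e_{is}$, according as the $s$-th bit of $\ell_i(x)$ is $1$ or $0$. This is an idempotent. Its image $Z_x\in\TT^\natural$ satisfies $\ev_V(Z_x)=V(\min x)$.

Let a chain $x'$ be obtained from $x$ by deleting the element of rank $i$. We claim that $\varepsilon_xr_i\varepsilon_{x'}=\varepsilon_xr_i$. Indeed, the factors of $\varepsilon_{x'}$ with first index $j\neq i$ commute with $r_i$ and are factors of $\varepsilon_x$. The other factors are the $e_{is}$, and $r_ie_{is}=r_i$. So $\varepsilon_xr_i$ is a morphism $Z_x\to Z_{x'}$. Since the $r_i$ commute, we obtain morphisms
\[
z_{x,x'}:Z_x\to Z_{x'}\quad(x'\subseteq x),\qquad z_{x,x'}z_{x',x''}=z_{x,x''}.
\]
The functor $\ev_V$ sends $z_{x,x'}$ to the map $V(\min x)\to V(\min x')$. In particular, $z_{x,x'}$ is invertible if $\min x=\min x'$.

We identify $c\in B$ with the chain $\{c\}$ and set
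\[
G_0(c)=Z_c,\qquad G_0(c<c')=z_{\{c,c'\},c}^{-1}\,z_{\{c,c'\},c'}.
\]
For $x=\{c<c'<c''\}$ we have
\[
z_{x,c}\,G_0(c<c')=z_{x,c'},\qquad z_{x,c'}\,G_0(c'<c'')=z_{x,c''}=z_{x,c}\,G_0(c<c'').
\]
Since $z_{x,c}$ is invertible, $G_0$ is a functor $B\to\TT^\natural$. By construction, $\ev_V$ sends it to $V$.

\emph{Step 2: a diagram in $h\CC$.}
By \eqref{eq:double} and full faithfulness, the functor $G_0\oplus G_0[1]$ is isomorphic to a functor $G:B\to\TT$. We claim that $G$ is isomorphic in $\TT$ to a functor $G':B\to h\CC$.

We add the elements of $B$ one at a time, along a linear extension. Assume that $G'$ is defined on the elements preceding $b$. By the calculus of fractions, the finitely many morphisms $G'(c)\cong G(c)\to G(b)$, for $c<b$, have a common denominator $G(b)\to N$. So they are represented by morphisms $f_c:G'(c)\to N$ of $h\CC$. The finitely many equations $G'(c<c')f_{c'}=f_c$ hold in $\TT$. Hence they hold in $h\CC$ after composition with a further denominator $N\to N'$. We set $G'(b)=N'$ and take these composites as the maps to it.

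\emph{Step 3: a kernel.}
The nerve of $B$ has no non-degenerate simplices of dimension greater than $2$. Choose a representative in $\CC$ of each morphism $G'(c<c')$, and a $2$-simplex witnessing each commutative triangle. This defines a functor $B\to\CC$, that is, an object of $\Fun(Q^{op}\times B,\Sp)$. Let $\RR$ be its linearization. The $B$-module $H_m(V\PP\RR)$ is the functor $c\mapsto H_m(\ev_VG'(c))$. It is isomorphic to $H_m(V\oplus V[1])$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stack}]
Let $\PP_a$ and $\RR_a$ be the restrictions of $\PP$ and $\RR$ to the $a$-th copy of $Q$ in $B$. Apply \eqref{eq:encoding} and Proposition \ref{prop:decoding} to the $B$-module equal to $V$ on the $a$-th copy and to zero on the other.
\end{proof}

\subsection{Stack words}

A \emph{stack word} is a word $u$ in the letters $\mathsf p_0,\mathsf p_1,\mathsf r_0,\mathsf r_1$. It acts partially on finite binary strings. The letter $\mathsf p_a$ appends $a$. The letter $\mathsf r_a$ removes the last bit, and is defined only if this bit is $a$. We call $u$ \emph{consistent} if it is defined on some string. Let $K_u$ be the corresponding composite of the kernels $\PP_a$ and $\RR_a$. For a $Q$-module $V$ and a string $s=s_1\cdots s_l$ we set $V_s=V\PP_{s_1}\cdots\PP_{s_l}$. By Theorem \ref{th:stack} this is a module, and it is nonzero if $V\neq0$.

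\begin{proposition}\label{prop:words}
If $u$ sends $s$ to $s'$, then $H_0(V_sK_u)\cong V_{s'}$, and every kernel killing $V_{s'}$ kills $V_sK_u$. Moreover, $K_u\neq0$ if and only if $u$ is consistent.
\end{proposition}
\begin{proof}
For a module $W$, let $\EE(W)$ be the closure under extensions of the objects $0$ and $W[i]$, $i\geq1$. Let $\AA(W)$ be the class of objects $C$ that fit in a triangle $C'\to C\to W$ with $C'\in\EE(W)$. Such an object has $H_0(C)\cong W$, and it is killed by every kernel killing $W$.

If a kernel sends $W$ into $\AA(W')$, then it sends $\EE(W)$ into $\EE(W')$. By the octahedral axiom, it sends $\AA(W)$ into $\AA(W')$. Theorem \ref{th:stack}(3) gives $W\PP_a\RR_a\in\AA(W)$. By induction on the length of $u$ we obtain $V_sK_u\in\AA(V_{s'})$. This proves the first statement, and shows that $K_u\neq0$ for consistent $u$.

Now let $u$ be inconsistent. Cancel factors $\mathsf p_a\mathsf r_a$ as long as possible. The result cannot be a product of letters $\mathsf r$ followed by a product of letters $\mathsf p$, since then $u$ would be consistent. So $u$ has a factor $\mathsf p_aw\mathsf r_b$, where $a\neq b$ and $w$ sends the empty string to itself. For any module $V$ we have $V\PP_aK_w\in\AA(V\PP_a)$, and $\RR_b$ kills $V\PP_a$. Hence $\PP_aK_w\RR_b=0$, and so $K_u=0$.
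\end{proof}

\section{Homological dimensions of tiled orders}

Using Proposition \ref{prop:realization}, we fix once and for all four circuits computing shifts of $\PP_0,\PP_1,\RR_0,\RR_1$. Shifts do not affect whether a composite vanishes, so we ignore them.

\subsection{Global dimension}

A configuration of a Turing machine consists of a state, a position of the head and an arbitrary filling of the two-sided infinite tape. The machine is \emph{mortal} if it halts from every configuration. Hooper \cite{Hoo} proved that mortality of Turing machines is undecidable.

If we fix the head at the origin, the space of configurations is compact. Those that survive $N$ steps form a closed set. So a machine is mortal if and only if the lengths of its computations are bounded.

\begin{proposition}\label{prop:machine}
From a Turing machine one can effectively construct a circuit from a finite poset to itself whose kernel is nilpotent if and only if the machine is mortal.
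\end{proposition}
\begin{proof}
Encode the tape symbols by distinct binary strings of the same length. For a symbol $a$ with code $a_1\cdots a_\nu$ we set
\[
\mathrm{push}(a)=\mathsf p_{a_1}\cdots\mathsf p_{a_\nu},\qquad \mathrm{pop}(a)=\mathsf r_{a_\nu}\cdots\mathsf r_{a_1}.
\]
We store the tape in a left and a right stack, with the scanned cell on top of the right one. A \emph{move} is a quadruple $(q,q',u,v)$ of two states and two stack words. Consider an instruction which reads $a$ in the state $q$, writes $b$ and passes to the state $q'$. If the head goes right, it gives the move
\[
(q,q',\mathrm{push}(b),\mathrm{pop}(a)).
\]
If the head goes left, it gives for each symbol $c$ the move
\[
(q,q',\mathrm{pop}(c),\mathrm{pop}(a)\,\mathrm{push}(b)\,\mathrm{push}(c)).
\]
Consider a sequence of $N$ moves with matching states. It is performed by the machine from some configuration if and only if the concatenation of its words $u$ and the concatenation of its words $v$ are both consistent. Here we use that all codes have the same length, so the parts of the initial stacks that are read consist of whole codes.

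Regard the set $A$ of states as a discrete poset. Let $\delta_{qq'}$ be the elementary kernel on $A$ given by $U=\{(q,q')\}$ and $Z=\varnothing$. By Lemma \ref{lem:closure} we can construct a circuit for the kernel
\[
K=\bigoplus_{(q,q',u,v)}\delta_{qq'}\boxtimes K_u\boxtimes K_v
\]
on $A\times Q\times Q$, where the sum is taken over all moves. The power $K^N$ is a direct sum indexed by sequences of $N$ moves. By \eqref{eq:box} and Proposition \ref{prop:words}, $K^N\neq0$ if and only if the machine has a computation of length $N$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\OO$ be any discrete valuation ring.
\begin{enumerate}
\item No algorithm decides, given the exponents $\lambda_{ij}\in\{0,1,2\}$ of a tiled order $\Lambda$ over $\OO$, whether $\gd\Lambda<\infty$.
\item For every computable function $f:\mathbb N\to\mathbb N$ there are $n$ and a tiled order $\Lambda\subseteq M_n(\OO)$ with exponents in $\{0,1,2\}$ such that
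\[
f(n)<\gd\Lambda<\infty .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Given a Turing machine, take the circuit from Proposition \ref{prop:machine}, lengthened if necessary so that $r\geq2$, and compute the exponents of its tiled order. By Theorem \ref{th:circuit} this order has finite global dimension if and only if the machine is mortal. So (1) follows from Hooper's theorem.

If (2) failed for some $f$, then the machine would be mortal if and only if $\gd\Lambda\leq f(n)+1$. This condition is decidable by Corollary \ref{cor:gldim}, which again contradicts Hooper's theorem.
\end{proof}

By Corollary \ref{cor:gldim}, we obtain the following statement about magnitude homology.

\begin{corollary}
Over any field, it is undecidable whether $\MH_m(X,M)=0$ for all large $m$. Here $X$ is a finite quasimetric space with integral distances, and $M$ is a finite-dimensional distance module given by matrices with entries $0$ and $1$.
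\end{corollary}

\subsection{Finitistic dimension}

\begin{theorem}\label{th:findim}
Over any discrete valuation ring there is a tiled order $\Lambda$ with exponents in $\{0,1,2\}$ which has lattices of arbitrarily large finite projective dimension. The distance algebra $\Lambda/\pi\Lambda$ also has finite-dimensional modules of arbitrarily large finite projective dimension.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the tiled order of a circuit of length $r\geq2$ for $\RR_0$. For $N\geq1$ set
\[
V=\KK_Q\,\PP_1\PP_0^N .
\]
By Proposition \ref{prop:words} and Theorem \ref{th:stack}(2), we have $V\RR_0^N\neq0$ and $V\RR_0^{N+1}=0$. Place $V$ on $Q_0$. By Theorem \ref{th:circuit}, the largest $m$ with $\bigoplus_b\Tor_m(V,b)\neq0$ exists and is at least $rN$.

The description \eqref{eq:encoding} of $\PP$ makes sense over $\OO$. So $V$ is the reduction of a functor $V_\OO$ with free values of finite rank. The kernel $L_\OO$ of the canonical epimorphism
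\[
\bigoplus_{a\in Q_0}V_\OO(a)\otimes\OO_{\succcurlyeq a}\longrightarrow V_\OO
\]
is a lattice diagram. Its reduction $L$ satisfies $\Tor_{i-1}(L,b)\cong\Tor_i(V,b)$ for $i\geq2$. By Proposition \ref{prop:three} and Theorem \ref{th:AI}, the lattice $L_\Lambda$ and the $\sigma X$-module $\overline L$ both have projective dimension $m-1\geq rN-1$.
\end{proof}

\subsection{Finite-dimensional algebras}

\begin{corollary}\label{cor:algebras}
Over any field, it is undecidable whether a finite-dimensional algebra with structure constants $0$ and $1$ has finite global dimension. The finite global dimensions of such algebras are not bounded by any computable function of the dimension.
\end{corollary}
\begin{proof}
Take a circuit as in Proposition \ref{prop:machine}. Let $D$ be the product of the incidence algebras of the posets $Q_j$, $j\in\ZZ/r$. Let $E=\bigoplus_jK_j$, regarded as a $D$-bimodule, and let $A=D\ltimes E$ be the trivial extension. Write $E^s$ for the $s$-th derived tensor power. Then $E$ is nilpotent in this sense if and only if $K$ is. We recall why this is equivalent to $\gd A<\infty$ (cf.\ \cite{MY}).

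A bounded complex $F$ of projective $D$-modules gives an exact sequence of complexes of $A$-modules
\[
0\to F\otimes_DE\to F\otimes_DA\to F\to0 ,
\]
where $E$ acts by zero on the outer terms. The algebra $D$ has finite global dimension, and the simple $A$-modules are $D$-modules. So if $E$ is nilpotent, iterating this sequence shows that $\gd A<\infty$.

Conversely, grade $A$ by placing $E$ in degree one. The same sequences show that, for a $D$-module $V$, the part of degree $s$ of $V\otimes^L_AD$ is $VE^s[s]$. Its homology lies in degrees at least $s$, so it vanishes for $s>\gd A$.

For given $m$ the condition $\gd A\leq m$ is decidable by linear algebra over the prime field. We conclude as in the proof of Theorem \ref{th:main}.
\end{proof}

\section{Appendix. Diagrams of finite spectra}

Here we prove Proposition \ref{prop:realization}. Let $Y$ be a finite poset. A \emph{$Y$-complex} is a finite pointed simplicial complex $W$ with pointed subcomplexes $W(y)$, $y\in Y$, such that $W(y)\subseteq W(y')$ for $y\leq y'$.

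\begin{lemma}\label{lem:cells}
For any $N\in\Fun(Y,\Sp)$, some shift of $N$ is equivalent to the functor $y\mapsto\Sigma^\infty W(y)$ for a $Y$-complex $W$.
\end{lemma}
\begin{proof}
Let $\mathbb S_y$ be the functor equal to the sphere spectrum on $\{y'\geq y\}$ and to zero elsewhere. Let $y$ be a minimal point of an upper set containing the support of $N$. The cofibre of the canonical map $N(y)\wedge\mathbb S_y\to N$ is supported on this upper set with $y$ removed. By induction, $N$ is obtained from zero by attaching finitely many cells, each a shift of some $\mathbb S_y$.

Assume that a shift of some stage is given by a $Y$-complex $W$. The next attaching map is an element of a stable homotopy group of some $W(y)$. Replace $W$ and all its subcomplexes by their joins with $S^0$, sufficiently many times. By the Freudenthal theorem and simplicial approximation, this element is then represented by a simplicial map from a triangulated sphere to $W(y)$. Attach its simplicial mapping cone to $W$ and to each $W(y')$ with $y'\geq y$. This gives a shift of the next stage.
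\end{proof}

\begin{lemma}\label{lem:chains}
For a $Y$-complex $W$, the object of $\DD(Y)$ given by the reduced chains of the complexes $W(y)$ is computed by a circuit from the one-point poset to $Y$.
\end{lemma}
\begin{proof}
Let $H$ be the set of pairs $(y,\tau)$, where $\tau$ is a simplex of $W(y)$. Order it by $(y,\tau)\leq(y',\tau')$ if $y\leq y'$ and $\tau\supseteq\tau'$. The pairs $(y,*)$, where $*$ is the base point, form an upper set $Z$. Let $f:H\to Y$ be the projection. We pull back from the point to $H$, replace the values on $Z$ by zero, and apply $f_!$.

The value of the result at $y$ is the relative chain complex of the nerves of the posets $H_y=f^{-1}\{y'\leq y\}$ and $Z\cap H_y$. The latter has a greatest element. The projection $(y',\tau)\mapsto\tau$ maps $H_y$ to the poset of simplices of $W(y)$, ordered by reverse inclusion. It is natural in $y$ and sends $Z\cap H_y$ to the base point. It is a homotopy equivalence, because it has the adjoint $\tau\mapsto(y,\tau)$. The assertion follows.
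\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:realization}]
Let $K$ be a topological kernel from $Q$ to $Q'$. By Lemmas \ref{lem:cells} and \ref{lem:chains}, after a shift $K$ is computed by a circuit from the point to $Q^{op}\times Q'$. The external product of this circuit with the identity of $Q$ computes the functor $V\mapsto V\boxtimes K$ with values in $\DD(Q\times Q^{op}\times Q')$.

The set $\{(a,a')\mid a\leq a'\text{ in }Q\}$ is a lower set of $Q\times Q^{op}$. So it defines an elementary kernel from $Q\times Q^{op}$ to the point. This kernel is the diagonal bimodule, and it sends $V\boxtimes V'$ to $V\otimes^L_QV'$. Appending its external product with the identity of $Q'$, we obtain a circuit computing $K$.
\end{proof}

\end{document}
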